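# Grammar logics with converse beyond regularity, and the decision problem for the axioms □ᵐp → □ⁿp

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demri and de Nivelle proved that regular grammar logics with converse are decidable. We prove decidability and the finite model property (FMP) for a strictly larger class of grammar logics with converse, whose rules need not be context-free. The class contains K ⊕ (□²p → □³p), for which both properties were long-standing open problems. We also determine exactly which finite sets of axioms □ᵐp → □ⁿp give a decidable logic, with or without converse and the universal modality. Every single axiom gives a decidable logic with the FMP, whereas K ⊕ (□³p → □²p) ⊕ (□⁴p → □⁵p) is undecidable.

## 1. Background and results

Let $\Sigma$ be a finite alphabet with a fixed-point-free involution $a\mapsto\bar a$, extended to words by $\overline{uv}=\bar v\bar u$. A *frame* is a structure $(W,(R_a)_{a\in\Sigma})$ with $R_{\bar a}=R_a^{-1}$. For a word $w$, let $R_w$ be the composition of the corresponding relations, with $R_\varepsilon$ the identity.

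A *system* $S$ is a finite set of rewrite rules $u\to v$. An *$S$-frame* satisfies $R_v\subseteq R_u$ for every rule, that is, it validates $[u]p\to[v]p$. In an $S$-frame, $u\Rightarrow_S^*w$ implies $R_w\subseteq R_u$.

The *full language* has all modalities $[a]$ for $a\in\Sigma$, the universal modality $[U]$, and nominals. In the one-relation case, the *basic language* has only $\Box$, and the *tense language* adds its converse.

### Previous results

A system is *regular* if its left sides are single letters, it is closed under $(u\to v)\mapsto(\bar u\to\bar v)$, and every language $L(a)=\{w:a\Rightarrow^*w\}$ is regular. Demri and de Nivelle [4] proved that satisfiability for such systems is in EXPTIME, by translation into the two-variable guarded fragment GF². Kikot, Shapirovsky and Zolin [10] proved that these logics admit filtration.

A longer left side demands the existence of intermediate worlds, and these methods do not apply. Even for the one-letter axioms $\Box^mp\to\Box^np$, only partial results were known.

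* The FMP for a single axiom with $m\le1$ or $n\le1$ is classical; see Gabbay [7].
* Extensions of K4 by such axioms have the FMP (Zakharyaschev [19]).
* For $m<n$, the FMP holds after adding a bound on the height of frames (Kudinov and Shapirovsky [13]). Dvorkin [5] treats other related logics.
* For $2\le m<n$, the FMP and decidability were open, already for $\Box^2p\to\Box^3p$. See [3, Problem 11.2], [18], and recently [17].
* For sets of axioms with $m>n>0$, Lyon and Ostropolski-Nalewaja [14] published an EXPSPACE procedure for the basic language. Gasquet [8] disputes its proof. We do not use that result.

### New results

Let $\Gamma$ be the set of letters occurring in a system $S$. Call $S$ *periodic* if:

1. all left sides are nonempty, and $\bar a\notin\Gamma$ whenever $a$ occurs in a left side;
2. there is a morphism $h$ from $\Gamma^*$ to a finite group such that, for each rule $u\to v$ with $|v|\ge2$, we have $u\Rightarrow_S^*w$ for every $w\in\Gamma^*$ with $h(w)=h(v)$.

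For example, $\{aa\to aaa\}$ is periodic, using length modulo 4. For any $u\in\{a,b\}^+$, the system $\{t\to tt,\ t\to a,\ t\to b,\ u\to t\}$ is periodic, using length modulo 3.

Call $S$ *layered* if $\Sigma$ has a partition $\Sigma_1,\dots,\Sigma_k$ into sets closed under converse, and $S=S_1\cup\dots\cup S_k$, where each $S_i$ is regular or periodic and
$$S_i\subseteq\Sigma_i^+\times(\Sigma_1\cup\dots\cup\Sigma_i)^*.$$
The systems of [4] are those consisting of one regular layer.

**Theorem A.** For every layered system $S$, satisfiability of the full language over $S$-frames has the FMP and is decidable.

Now let $P$ be a finite set of pairs $(m,n)$ of distinct natural numbers. A *$P$-frame* $(W,R)$ satisfies $R^n\subseteq R^m$ for all $(m,n)\in P$. By Sahlqvist's theorem [2], the basic logic of these frames is $\mathrm K\oplus\{\Box^mp\to\Box^np:(m,n)\in P\}$.

Call $(m,n)$ *shortening* if $m<n$, and *stretching* if $m>n$. Define:

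* $\mu$ to be the least $m$ in a shortening pair of $P$, or $\infty$ if there is none;
* $\Lambda$ to be the additive monoid generated by the numbers $m-n$, for stretching pairs of $P$ with $n\le1$.

A pair $(m,n)\in P$ is *critical* if
$$2\le n<m<\mu\qquad\text{and}\qquad m-n\notin\Lambda .$$

**Theorem B.** Satisfiability over $P$-frames is classified as follows.

| $P$ contains | basic or tense language | with $[U]$ added |
|---|---|---|
| no critical pair | FMP, decidable | FMP, decidable |
| a critical pair, no shortening pair | FMP, decidable | undecidable |
| a critical pair and a shortening pair | undecidable | undecidable |

The undecidability results do not need converse, and the FMP fails in those cases.

**Corollary.** For all $m,n$, the logic $\mathrm K\oplus(\Box^mp\to\Box^np)$ and its tense extension have the FMP and are decidable. Its global consequence relation is undecidable exactly when $2\le n<m$. The logic $\mathrm K\oplus(\Box^3p\to\Box^2p)\oplus(\Box^4p\to\Box^5p)$ is undecidable.

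Theorem A extends the decidability result of [4], but its proof gives no complexity bound. The EXPTIME bound of [4] cannot extend to our class unless EXPTIME = NEXPTIME:

**Proposition C.** Satisfiability for $\mathrm K\oplus(\Box^2p\to\Box^3p)$ is NEXPTIME-hard.

The main construction puts a Noetherian topology on a frame and uses finitely many irreducible closed sets as worlds. Kruskal's theorem has been used for other modal decision problems [6, 11, 16], and Noetherian spaces as a generalization of well-quasi-orders were developed by Goubault-Larrecq [9].

## 2. Filtrations

A *colouring* of a frame is a map $c$ from $W$ to a finite set. A *$c$-filtration* is a finite frame $H$ with a surjection $f:W\to H$ and a map $c'$ such that $c=c'\circ f$ and:

* **(F1)** $xR_ay$ implies $f(x)R^H_af(y)$;
* **(F2)** $sR^H_at$ implies $xR_ay$ for some $x,y$ with $c(x)=c'(s)$ and $c(y)=c'(t)$.

A system $S$ *admits filtration* if every $S$-frame has, for every colouring $c$, a $c$-filtration that is an $S$-frame. The next lemma is standard.

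**Lemma 1.** If $S$ admits filtration, the full language has the FMP over $S$-frames. For each of our languages, the FMP over $S$-frames implies decidability.

*Proof.* Given a model of $\varphi$, colour each world by the set of subformulas of $\varphi$ true there. In a $c$-filtration, interpret the variables and nominals of $\varphi$ according to $c'$. Nominals remain singletons because $f$ is onto. By induction, a subformula holds at $s$ iff it belongs to $c'(s)$. The two directions for a modality $[a]$ use (F1) and (F2), and the case of $[U]$ uses surjectivity.

The $S$-frames are defined by a first-order sentence, so unsatisfiability is recursively enumerable by the standard translation. With the FMP, satisfiability is recursively enumerable too. ∎

**Lemma 2** (see [10]). Regular systems admit filtration.

*Proof.* Let $\eta$ be a morphism from $\Sigma^*$ to a finite monoid that recognizes all the $L(a)$. Put
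$$f(x)=\bigl(c(x),\ \{(\eta(w),c(y)):xR_wy\}\bigr),\qquad H=f(W).$$
Let $R^0_a$ be the image of $R_a$ under $f$, and let $R^H_a=\bigcup_{w\in L(a)}R^0_w$. This is an $S$-frame, because $L(\bar a)=\overline{L(a)}$ and $L(b_1)\cdots L(b_n)\subseteq L(a)$ for each rule $a\to b_1\cdots b_n$. Condition (F1) is clear.

If $sR^0_wt$, then $(\eta(w),c'(t))$ belongs to the second component of $s$. This follows by induction on $w$, adding letters on the left. Suppose also that $w\in L(a)$ and $s=f(x)$. Then $xR_{w'}y$ for some $w'$ with $\eta(w')=\eta(w)$ and some $y$ of colour $c'(t)$. As $w'\in L(a)$, we have $xR_ay$. This proves (F2). ∎

## 3. Proof of Theorem A

Fix a periodic system $S$, its morphism $h:\Gamma^*\to G$, an $S$-frame, and a colouring $c$. For $g\in G$ put
$$E_g=\bigcup\{R_w:w\in\Gamma^*,\ h(w)=g\}.$$
Then $E_1$ is reflexive, $E_gE_{g'}\subseteq E_{gg'}$, and $R_a\subseteq E_{h(a)}$ for $a\in\Gamma$. Periodicity gives
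$$E_{h(v)}\subseteq R_u\quad\text{for each rule }u\to v\text{ with }|v|\ge2.\tag{1}$$
We write $E[X]$ for the set of $E$-successors of points of $X$.

### 3.1 A Noetherian topology

Consider finite rooted trees with nodes labelled by colours and edges labelled by elements of $G$. A *realization* of such a tree $t$ is a colour-preserving map from its nodes to $W$ that sends each parent–child edge labelled $g$ into $E_g$. It need not be injective. Let $[t]$ be the set of images of the root under realizations.

The sets $[t]$ cover $W$. If two trees have different root colours, their sets are disjoint. Otherwise the intersection of their sets is given by gluing the roots. So the sets $[t]$ form a basis of a topology on $W$. We write $\operatorname{cl}$ for its closure operator. Colour classes are given by one-node trees, so they are open, and hence also closed.

**Lemma 3.**

(a) There is no infinite strictly decreasing sequence of closed sets.

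(b) $E_g[\operatorname{cl}X]\subseteq\operatorname{cl}(E_g[X])$ for all $X\subseteq W$ and $g\in G$.

(c) If $Z$ is closed and contained in a colour class $C$, then $\operatorname{cl}(E_1[Z])\cap C\subseteq Z$.

*Proof.* (a) We use Kruskal's theorem [12] in the following form. In every infinite sequence of finite rooted trees with node labels from a finite set, some tree embeds into a later one by an injection preserving labels and the ancestor relation.

Given trees $t_0,t_1,\dots$ of our kind, label each node by its colour, the product of the edge labels on the path from the root to it, and a bit marking the root. Take $i<j$ and an embedding of $t_i$ into $t_j$. It preserves the root. By cancellation in $G$, it maps the ends of an edge labelled $g$ to the ends of a path whose labels have product $g$. Composing it with a realization of $t_j$ therefore gives a realization of $t_i$. Thus $[t_j]\subseteq[t_i]$.

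Suppose $U_0\subsetneq U_1\subsetneq\cdots$ are open. Choose $t_i$ with $[t_i]\subseteq U_{i+1}$ and $[t_i]\not\subseteq U_i$. For $i<j$ as above, $[t_j]\subseteq[t_i]\subseteq U_j$, a contradiction.

(b) For open $U$, the set $E_g^{-1}[U]$ is open: it is obtained by adding a new root, of any colour, to the trees defining $U$. Let $x\in\operatorname{cl}X$ and $xE_gy$, and let $U\ni y$ be open. Then $E_g^{-1}[U]$ contains $x$, so it meets $X$. Hence $U$ meets $E_g[X]$.

(c) Let $y\in\operatorname{cl}(E_1[Z])\cap C$ and $y\in[t]$. There are $x\in Z$ and $y'\in[t]$ with $xE_1y'$. The points $x,y,y'$ have the same colour, and $E_1E_g\subseteq E_g$. So moving the root of a realization from $y'$ to $x$ shows that $x\in[t]$. Every basic neighbourhood of $y$ thus meets $Z$, and $y\in Z$. ∎

A nonempty closed set is *irreducible* if it is not the union of two proper closed subsets. An irreducible set contained in a finite union of closed sets is contained in one of them. In particular, it lies in one colour class. By (a) and the usual Noetherian induction, every closed set is the union of its finitely many maximal irreducible closed subsets, called its *components*.

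### 3.2 A finite family of irreducible sets

**Lemma 4.** There is a finite family $H$ of irreducible closed sets that contains the components of

* $W$;
* $\operatorname{cl}(R_a[Z])$, for all $Z\in H$ and $a\in\Gamma$;
* $Z\cap Z'$, for all $Z,Z'\in H$.

*Proof.* Put the components of $W$ in a queue. To process a set $Z$, form the components of $\operatorname{cl}(R_a[Z])$ for each $a\in\Gamma$, and of $Z\cap Z'$ for each previously processed $Z'$. Add those not seen before to the queue, and call them the children of $Z$.

This produces a finitely branching forest of distinct sets, with finitely many roots. Its set of nodes has the required closure properties. Each child of $Z$ is contained in $\operatorname{cl}(E_g[Z])$ for some $g$; for an intersection, take $g=1$.

Suppose the forest is infinite. By König's lemma it has an infinite branch $Z_0,Z_1,\dots$, with $Z_{i+1}\subseteq\operatorname{cl}(E_{g_i}[Z_i])$. By Lemma 3(b),
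$$Z_j\subseteq\operatorname{cl}(E_{g_i\cdots g_{j-1}}[Z_i])\qquad(i<j).$$
Choose infinitely many indices $i$ on which both the colour of $Z_i$ and the product $g_0\cdots g_{i-1}$ are constant. For two such indices $i<j$ we have $g_i\cdots g_{j-1}=1$, so $Z_j\subseteq Z_i$ by Lemma 3(c). The sets are distinct, which contradicts Lemma 3(a). ∎

### 3.3 The filtration

**Proposition 5.** Periodic systems admit filtration.

*Proof.* Take $H$ from Lemma 4, and let $c'(Z)$ be the colour of the points of $Z$.

*The map.* Each $x\in W$ lies in a least member of $H$. Indeed, let $Z$ be a minimal member containing $x$, and let $x\in Z'\in H$. Some component of $Z\cap Z'$ contains $x$. By minimality it equals $Z$, so $Z\subseteq Z'$. Let $f(x)$ be this least member.

The map $f$ is onto. An irreducible $Z\in H$ is not covered by the finitely many members of $H$ properly contained in it, and any uncovered point $x\in Z$ has $f(x)=Z$.

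*The relations.* For $a\in\Gamma$ define
$$Z\,R'_a\,Z'\iff Z'\subseteq\operatorname{cl}(R_a[Z]).$$
If $xR_ay$, then $y$ lies in a component of $\operatorname{cl}(R_a[f(x)])$. That component belongs to $H$, so it contains $f(y)$. This gives (F1). If $ZR'_aZ'$, the open colour class containing $Z'$ meets $\operatorname{cl}(R_a[Z])$, so it meets $R_a[Z]$. This gives (F2).

For $a\notin\Gamma$, let $R'_a$ be the largest relation satisfying (F2). For all $a$, put
$$R^H_a=R'_a\cap(R'_{\bar a})^{-1}.$$
This makes $H$ a $c$-filtration. If $a$ occurs in a left side, then $\bar a\notin\Gamma$, and so $R^H_a=R'_a$. It therefore suffices to prove $R'_v\subseteq R'_u$ for each rule $u\to v$.

*The rules.* We first show that, for $Z,Z'\in H$ and any $u\in\Gamma^+$,
$$Z'\subseteq\operatorname{cl}(R_u[Z])\ \Longrightarrow\ Z\,R'_u\,Z'.\tag{2}$$
For $|u|=1$ this is the definition. Let $u=au'$ with $u'$ nonempty, and let $Y_1,\dots,Y_r\in H$ be the components of $\operatorname{cl}(R_a[Z])$. Then
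$$Z'\subseteq\operatorname{cl}(R_u[Z])\subseteq\bigcup_i\operatorname{cl}(R_{u'}[Y_i]).$$
By irreducibility, $Z'\subseteq\operatorname{cl}(R_{u'}[Y_i])$ for some $i$. By induction $Z\,R'_a\,Y_i\,R'_{u'}\,Z'$, which proves (2).

Now let $u\to v$ be a rule and suppose $ZR'_vZ'$. If $|v|\le1$, then
$$Z'\subseteq\operatorname{cl}(R_v[Z])\subseteq\operatorname{cl}(R_u[Z]).$$
If $|v|\ge2$, repeated use of Lemma 3(b), followed by (1), gives
$$Z'\subseteq\operatorname{cl}(E_{h(v)}[Z])\subseteq\operatorname{cl}(R_u[Z]).$$
In both cases (2) yields $ZR'_uZ'$. ∎

### 3.4 Combining layers

We show by induction on the number $k$ of layers that layered systems admit filtration. Lemma 2 and Proposition 5 cover $k=1$.

Let $k>1$, and take an $S$-frame with a colouring $c$. First choose a $c$-filtration $f_1:W\to H_1$ of the whole frame that satisfies $S_k$. Next regard $f_1$ as a colouring. By induction, the reduct to $\Sigma\setminus\Sigma_k$ has an $f_1$-filtration $f:W\to H$ satisfying the lower layers. Write $f_1=\pi\circ f$, and note that $\pi$ is onto. For $a\in\Sigma_k$ define
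$$sR^H_at\iff\pi(s)R^{H_1}_a\pi(t).$$

The map $\pi$ preserves every relation. For lower letters this follows from (F2) for $f$ and (F1) for $f_1$. Hence $H$ inherits (F2) with respect to $c$ from $H_1$. Condition (F1) is clear.

Finally, let $u\to v$ belong to $S_k$ and suppose $sR^H_vt$. Then $\pi(s)R^{H_1}_v\pi(t)$, so $\pi(s)R^{H_1}_u\pi(t)$. Since $u\in\Sigma_k^+$, arbitrary preimages of the intermediate points witness $sR^H_ut$. Thus $H$ is an $S$-frame, and Lemma 1 gives Theorem A. ∎

## 4. The decidable cases of Theorem B

We identify a pair $(m,n)$ with the rule $a^m\to a^n$.

**Proposition 6.** If $P$ has no critical pair, it admits filtration.

*Proof.* **Case $\mu\ge1$.** Delete the stretching pairs with $n\ge2$ and $m-n\in\Lambda$. They follow from the pairs with $n\le1$, so the class of frames is unchanged. We show that the remaining system is periodic. Its left sides are nonempty.

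Let $N$ exceed every number in $P$ and be divisible by $n-m$ for each shortening pair. Let $h$ be length modulo $N$. For each remaining pair with $n\ge2$, we need $a^m\Rightarrow^*a^{n+jN}$ for all $j\ge0$.

For a shortening pair, iterate its own rule. A remaining stretching pair with $n\ge2$ has $m\ge\mu$, since it is not critical. A shortening rule with left side $a^\mu$ gives $a^m\Rightarrow^*a^{m+jN}$, and the pair's own rule then gives $a^{n+jN}$. So Proposition 5 applies.

**Case $\mu=0$.** Here $R^N\subseteq\mathrm{Id}$ for some $N\ge1$, so every walk $x_0,\dots,x_N$ is closed. Read its indices modulo $N$. If $x_iRy$, the walk $x_{i+1},\dots,x_{i+N},y$ shows that $y=x_{i+1}$. Similarly, $x_{i-1}$ is the only predecessor of $x_i$.

The frame is therefore the disjoint union of a part where $R$ is a permutation $\sigma$ with $\sigma^N=\mathrm{Id}$, and a part where $R^N=\varnothing$. It suffices to filter each nonempty part.

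On the first part use $f(x)=(c(\sigma^ix))_{0\le i<N}$, with cyclic shift as the relation on the image. Each rule says $\sigma^n=\sigma^m$, and the image inherits this equation.

On the second part, each pair with $m=0$ or $m>n$ forces $R^n=\varnothing$, since otherwise there would be arbitrarily long walks. Add to the colour of each point the length of the longest walk starting there. By (F2), this number strictly decreases along the edges of any filtration, so each condition $R^n=\varnothing$ is preserved. The other pairs have $1\le m<n$, and the first case supplies a filtration satisfying them. ∎

**Proposition 7.** If all pairs of $P$ are stretching, the tense language has the FMP over $P$-frames.

*Proof.* Let $\varphi$ be satisfied in a model on a $P$-frame $(W,R)$. Write $x\sim_ey$ if $x$ and $y$ agree on all tense formulas of depth at most $e$ in the variables of $\varphi$. This equivalence has finite index and the usual back-and-forth property: if $x\sim_{e+1}x'$ and $xRy$, then $x'Ry'$ for some $y'\sim_ey$, and likewise for predecessors.

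Choose $k$ greater than the depth of $\varphi$, and $B\ge1$ with $B\ge m+n$ for all $(m,n)\in P$. Define a finite model as follows.

* There are worlds $(\ell,x)$ of *level* $\ell$, for $1\le\ell\le k$ and $x\in W$ taken modulo $\sim_{2kB}$. The world $(\ell,x)$ satisfies the same variables of $\varphi$ as $x$.
* There is an edge $(\ell,x)\to(\ell',y)$ iff $|\ell-\ell'|\le1$ and $x'Ry'$ for some $x'\sim_ex$ and $y'\sim_ey$, where $e=B(\ell+\ell')$.
* There is one world $*$ of level $0$. It has a loop, and edges to and from all worlds of level 1.

A formula of depth less than $\ell$ in the variables of $\varphi$ holds at $(\ell,x)$ iff it holds at $x$. For the induction step, consider $\Diamond\psi$, so that $\ell\ge2$. A witness $y$ for $x$ gives a witness $(\ell,y)$. Conversely, a witness $(\ell',y)$ has $\ell'\ge\ell-1$, so $y\models\psi$. For $x',y'$ as in the definition of the edge, $e\ge\ell$ gives in turn $y'\models\psi$, $x'\models\Diamond\psi$ and $x\models\Diamond\psi$. The converse modality is symmetric. Thus the finite model satisfies $\varphi$.

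Fix $(m,n)\in P$ and a walk of length $n$ with levels $\ell_0,\dots,\ell_n$. Write its worlds of positive level as $(\ell_i,x_i)$. We find a walk of length $m$ with the same ends.

**Case $\ell_0+\ell_n\le m$.** Suppose $\ell_0\ge1$. By the preceding paragraph, $x_0\models\Diamond^s\top$ for $s=\min(n,\ell_0-1)$. If $s=n$, then $R^n\subseteq R^m$ gives arbitrarily long walks from $x_0$. In either case there is a walk of length $\ell_0-1$ from $x_0$. Give its points the levels $\ell_0,\dots,1$ and then move to $*$.

So the first world reaches $*$ in $\ell_0$ steps, which is also true when $\ell_0=0$. Symmetrically, $*$ reaches the last world in $\ell_n$ steps. The loop at $*$ supplies the remaining steps.

**Case $\ell_0+\ell_n>m$.** Put $d=\ell_0+\ell_n-n+1$. We have $\ell_i\ge\ell_0-i$ and $\ell_i\ge\ell_n-(n-i)$. Hence all $\ell_i$ are positive, and $\ell_i+\ell_{i+1}\ge d$ for $i<n$.

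Applying the back-and-forth property $n$ times gives $z$ with $x_0R^nz$ and $z\sim_{Bd-n}x_n$. Since $R^n\subseteq R^m$, there is a walk
$$x_0=s_0\,R\,s_1\,R\cdots R\,s_m=z.$$
Applying the property backwards from $x_n$, and using $B\ge m+n$, gives a walk $t_0R\cdots Rt_m=x_n$ with $t_i\sim_{B(d-1)}s_i$ for all $i$.

For $0\le i<m$, compare the numbers $\ell_0-i$ and $\ell_n-m+i+1$. Since $|\ell_0-\ell_n|\le n<m$, their difference is nonnegative at $i=0$ and nonpositive at $i=m-1$. It changes in steps of 2, so for some $i$ they differ by at most 1. Their sum is $\ell_0+\ell_n-m+1$, which lies between $2$ and $d-1$. In particular, both are positive. Therefore
$$(\ell_0,s_0),\dots,(\ell_0-i,s_i),\ (\ell_n-m+i+1,t_{i+1}),\dots,(\ell_n,t_m)$$
is the required walk. The edge between its two parts is witnessed by $s_iRs_{i+1}$. ∎

With Lemma 1, these two propositions give all the positive entries of Theorem B.

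## 5. The undecidable cases of Theorem B

Fix a critical pair $(m,n)\in P$ with $m$ least. Put
$$r=n-1,\qquad q=m-1,\qquad M=m+1,$$
so that $1\le r<q$.

We reduce from the following problem, which is undecidable by Berger's theorem [1] and compactness. Given a finite set $T$ and relations $\mathsf{Hor},\mathsf{Ver}\subseteq T^2$, is there a map $\tau:\mathbb N^2\to T$ with $(\tau(i,j),\tau(i+1,j))\in\mathsf{Hor}$ and $(\tau(i,j),\tau(i,j+1))\in\mathsf{Ver}$ for all $i,j$?

The inclusion $R^n\subseteq R^m$ will generate each row of a tiling from the previous row. Auxiliary vertices will satisfy all the other demands of $P$.

### 5.1 A finite graph of colours

The digraph $Q$ has a vertex $\rho$ and the vertices
$$(j,k,t,e)\in\mathbb Z_M\times\mathbb Z_{rqM}\times T\times\mathbb Z_2.$$
We call the coordinates *row index*, *position*, *tile* and *bit*. There are three kinds of edges.

* *Start edges:* $\rho\to(j,1,t,e)$.
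* *Horizontal edges:* $(j,k,t,e)\to(j,k+1,t,e)$, and also the *advancing* edges $(j,k,t,e)\to(j,k+1,t',e+1)$ when $q\mid k$ and $(t,t')\in\mathsf{Hor}$.
* *Bridges:* $(j+1,k,t',e)\to(j,k',t,e)$ when $(t,t')\in\mathsf{Ver}$ and, for some integer $i$, we have $k\equiv qi\pmod{qM}$ and $k'\equiv ri+1\pmod{rM}$.

Let $\gamma$ have row index $j$ and position $k'$. Call $(\alpha,\gamma)$ *special* in either of these cases:

* $\alpha=\rho$ and $k'\equiv r+1\pmod{rM}$;
* $\alpha$ has row index $j+1$ and position $k$, and for some $i$ we have $k\equiv qi\pmod{qM}$ and $k'\equiv r(i+1)+1\pmod{rM}$.

**Lemma 8.** A walk in $Q$ of length $\ell\le m$ joining a special pair has one of two forms:

* *short:* a start edge or a bridge, followed by $r$ horizontal edges, so $\ell=n$;
* *long:* $q$ edges that are not bridges, followed by a bridge, so $\ell=m$.

*Proof.* Bridges leave only positions divisible by $q$. Suppose the walk starts at $\rho$. If it contains a bridge, at least $q$ edges precede that bridge, so the walk is long. Otherwise $\ell-1\equiv r\pmod{rM}$, which forces $\ell-1=r$.

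Suppose it starts elsewhere. The number of bridges is $1$ modulo $M$, hence exactly one. Either $0$ or $q$ edges precede the bridge. In the second case the walk is long. In the first, the bridge ends at a position congruent to $ri+1$ modulo $rM$, because $k$ determines $i$ modulo $M$. Again $\ell-1\equiv r\pmod{rM}$, and the walk is short. ∎

### 5.2 Padding

Let $g_1,\dots,g_s$ be the defining generators of $\Lambda$, and put $A=\mathbb Z_{g_1}\times\dots\times\mathbb Z_{g_s}$. This is the trivial group if $s=0$.

Let $\kappa:D\to Q$ be a digraph homomorphism. Identify each vertex $x$ with $(x,0)$, and put $\kappa(x,z)=(\kappa(x),z)$ for $z\in A$. The digraph $D^\sharp$ has the vertices $D\times A$, together with *auxiliary* vertices $\infty$ and $[i,\alpha]$ for $1\le i\le q$ and $\alpha\in Q\times A$. With $v$ ranging over $D\times A$, its edges are:

1. the edges of $D$, on $D\times\{0\}$;
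2. the *$A$-edges* $(x,z)\to(x,z')$, where $z'$ is obtained by adding 1 to one coordinate of $z$;
3. a loop at every auxiliary vertex;
4. $v\to[1,\kappa(v)]$, $\ [i,\alpha]\to[i+1,\alpha]$ for $i<q$, and $[q,\alpha]\to\infty$;
5. an edge from $\infty$ to every vertex;
6. $[q,\alpha]\to v$, unless $(\alpha,\kappa(v))$ is special.

Both members of a special pair are understood to have $A$-coordinate $0$.

Define $Q^\sharp$ using the identity map on $Q$. Then $\kappa$ extends to a homomorphism $D^\sharp\to Q^\sharp$ that fixes the auxiliary vertices.

**Lemma 9.** Every walk of length $m$ in $Q^\sharp$ joining a special pair $(\alpha,\gamma)$ is a long walk in $Q$.

*Proof.* An excursion through auxiliary vertices takes at least $m$ steps. So if the walk meets them, it must be $\alpha,[1,\alpha],\dots,[q,\alpha],\gamma$. Clause 6 excludes this.

Now delete the $A$-edges from the walk. Their number belongs to $\Lambda$, because the $A$-coordinate starts and ends at $0$. By Lemma 8, the remaining walk has length $n$ or $m$. Since $m-n\notin\Lambda$, no edge was deleted and the walk is long. ∎

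### 5.3 The formula

Let $N(\rho)$ be the set of targets of start edges. For a vertex $\alpha\in Q$ with position $k$, let $N(\alpha)$ be the set of targets of its advancing edges if $q\mid k$, and of its unique horizontal edge otherwise.

Use variables $b$ and $p_\alpha$ for $\alpha\in Q^\sharp$. Let $\theta$ be the conjunction of the statement that exactly one $p_\alpha$ holds with the formulas
$$p_\alpha\to\Box\bigvee_{\alpha\to\beta\text{ in }Q^\sharp}p_\beta\quad(\alpha\in Q^\sharp),$$
$$b\wedge p_\alpha\to\Diamond\Bigl(b\wedge\bigvee_{\beta\in N(\alpha)}p_\beta\Bigr)\quad(\alpha\in Q).$$

**Lemma 10.** If a tiling exists, some model on a $P$-frame satisfies $\theta$ everywhere and $b\wedge p_\rho$ somewhere.

*Proof.* Let $D$ have the vertices $\rho$ and $(j,k)$ for $j\ge0$, $k\ge1$, and the edges
$$\rho\to(j,1),\qquad(j,k)\to(j,k+1),\qquad(j+1,qi)\to(j,ri+1)\quad(i\ge1).$$
Define column numbers by
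$$\nu_0(k)=\lceil k/q\rceil-1,\qquad\nu_{j+1}(k)=\nu_j(r\lceil k/q\rceil+1).$$
By induction on $j$, using $r<q$, the difference $\nu_j(k+1)-\nu_j(k)$ is $0$ or $1$, and it is $0$ unless $q\mid k$. Given a tiling $\tau$, we therefore obtain a homomorphism $\kappa:D\to Q$ by putting $\kappa(\rho)=\rho$ and
$$\kappa(j,k)=\bigl(j\bmod M,\ k\bmod rqM,\ \tau(\nu_j(k),j),\ \nu_j(k)\bmod2\bigr).$$

On $D^\sharp$, interpret the $p_\alpha$ through $\kappa$. Make $b$ true exactly at $\rho$ and the vertices $(0,k)$. Then $\theta$ holds everywhere, and $b\wedge p_\rho$ holds at $\rho$. The edge relation $R$ of $D^\sharp$ has three properties.

(i) *$R^\ell$ is universal for every $\ell>m$.* Every vertex reaches $\infty$ in at most $m$ steps, and $\infty$ has an edge to every vertex, including itself.

(ii) *$R^\ell\subseteq R^m$ for every $\ell<m$.* A walk through an auxiliary vertex can be lengthened using a loop. Consider any other walk of length $\ell$, from $v$ to $v'$. If $(\kappa(v),\kappa(v'))$ is not special, clauses 4 and 6 give a walk of length $m$.

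If the pair is special, delete the $A$-edges. By Lemma 8, the image of the resulting walk is short. So $v'=(j,r(i+1)+1)$ for some $i,j\ge0$, with $v=\rho$ if $i=0$ and $v=(j+1,qi)$ otherwise. There is then a walk of length $m$ from $v$ to $v'$ through $(j+1,q(i+1))$.

(iii) *$\mathrm{Id}\subseteq R^g$ for every $g\in\Lambda$.* Use $A$-edges or loops.

Now let $(m',n')\in P$. If $m'>m$, its inclusion holds by (i). This covers all shortening pairs, since $\mu>m$. If $m'=m$, use (ii). If $m'<m$, the pair is stretching and not critical, so $m'-n'\in\Lambda$ and (iii) applies. Thus $D^\sharp$ is a $P$-frame. ∎

**Lemma 11.** Suppose that, in a model on a $P$-frame, $w\models b\wedge p_\rho$ and $\theta$ holds throughout $R^*[w]$. Then a tiling exists.

*Proof.* The variables $p_\alpha$ define a homomorphism from $R^*[w]$ to $Q^\sharp$. We describe points and edges by their images. A *row* is an infinite walk $w=x_0,x_1,\dots$ consisting of a start edge followed by horizontal edges.

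For a row $x$, let $\nu_x(k)$ count the advancing edges among its first $k$ edges. For $k\ge1$, the tile of $x_k$ depends only on $\nu_x(k)$. If $\nu_x$ is unbounded, the row thus defines an infinite sequence of tiles satisfying $\mathsf{Hor}$. The clauses for $b$ provide one row with $\nu_x$ unbounded.

Given a row $x$, we construct a row $y$ with a bridge $y_{qi}\to x_{ri+1}$ for every $i\ge1$. Start with $y_0=w$, so $y_0Rx_1$. Suppose $y$ has been constructed up to $y_{qi}$. Then
$$y_{qi}\ R^n\ x_{r(i+1)+1},$$
and the images of these two points form a special pair. Since $R^n\subseteq R^m$, the points are also joined by a walk of length $m$. By Lemma 9 that walk is long. Take its interior points as $y_{qi+1},\dots,y_{q(i+1)}$.

We claim that
$$\nu_y(qi)=\nu_x(ri+1)\qquad(i\ge1).$$
Advancing edges leave only positions divisible by $q$, and $r+1\le q$. Hence both sides are $0$ for $i=1$, and each increases by $0$ or $1$ when $i$ increases by one. Bridges preserve the bit, and the advancing edges are exactly the horizontal edges that flip it. So the two increments agree, which proves the claim.

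If $\nu_x$ is unbounded, the common value therefore runs through all of $\mathbb N$. Then $\nu_y$ is unbounded, and the bridges show that the two tile sequences satisfy $\mathsf{Ver}$ in every column. Iterating the construction gives a tiling. ∎

By Lemmas 10 and 11, a tiling exists iff $b\wedge p_\rho\wedge[U]\theta$ is satisfiable over $P$-frames. Equivalently, $\neg(b\wedge p_\rho)$ is not a global consequence of $\theta$.

If $P$ also has a shortening pair $(m_0,n_0)$, then $R^*=\bigcup_{i<n_0}R^i$ in every $P$-frame. A tiling then exists iff the basic formula
$$b\wedge p_\rho\wedge\bigwedge_{i<n_0}\Box^i\theta$$
is satisfiable. The failure of the FMP follows from Lemma 1. This completes the proof of Theorem B. ∎

For the Corollary, note that a singleton $P$ never falls in the third row of the table, and its pair is critical exactly when $2\le n<m$. The case $m=n$ corresponds to $P=\varnothing$. In $P=\{(3,2),(4,5)\}$, the first pair is critical and the second is shortening.

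## 6. Proof of Proposition C

The following problem is NEXPTIME-complete [15, Chapter 20]. Given a tile system, a tile $t_0$, and $N$ in binary, is there a tiling of the $N\times N$ square with $t_0$ at the origin?

A *record* consists of a position in the square and a tile. Two records are *compatible* if equal positions carry equal tiles and adjacent positions carry matching tiles. Using polynomially many variables, give each world a flag $b$ and three records, called *own*, *in* and *out*. A formula $\theta$ of polynomial size expresses the following conditions on a world $x$, with equalities between worlds written bit by bit.

1. The three records are well formed, and $\mathit{in}(x)$ is compatible with $\mathit{out}(x)$.
2. Every successor $y$ satisfying $b$ has $\mathit{own}(y)=\mathit{out}(x)$.
3. If $x\models b$, then $x\models\Diamond b$, and every successor $y$ has $\mathit{in}(y)=\mathit{own}(x)$.
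4. If $x\models b$, the position of $\mathit{out}(x)$ immediately follows that of $\mathit{own}(x)$ in cyclic lexicographic order, and $\mathit{own}(x)$ has tile $t_0$ if its position is the origin.

Suppose $b\wedge\theta\wedge\Box\theta\wedge\Box^2\theta$ holds at a point of a frame with $R^3\subseteq R^2$. Then $\theta$ holds at all reachable points. So there is an infinite walk of $b$-worlds whose own positions cycle through the square. For each position, choose a record that occurs infinitely often as an own record on this walk.

Any two chosen records occur at worlds $x,y$ with $xR^\ell y$ for some $\ell\ge2$. Hence $xRzRy$ for some $z$, and the two records are $\mathit{in}(z)$ and $\mathit{out}(z)$. They are compatible, so the chosen records form a tiling.

Conversely, given a tiling, arrange its records in order as the own records of a directed cycle of $b$-worlds. For each of these worlds, let *in* and *out* be the own records of its predecessor and successor. For every ordered pair $x,y$ on the cycle, add a world $z_{xy}$ with $b$ false, an arbitrary own record, $\mathit{in}(z_{xy})=\mathit{own}(x)$ and $\mathit{out}(z_{xy})=\mathit{own}(y)$. Add the edges $x\to z_{xy}\to y$ and all edges between the new worlds, including loops. Then $R^2$ is universal and $\theta$ holds everywhere. ∎
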